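\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

{\theoremstyle{definition}\newtheorem{remark}{Remark}[section]}
\newtheorem{proposition}[remark]{Proposition}
\newtheorem{lemma}[remark]{Lemma}
\newtheorem{theorem}[remark]{Theorem}
\newtheorem{corollary}[remark]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\db}{\bar\partial}

\begin{document}
\renewcommand\theenumi{\alph{enumi}}
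\renewcommand\labelenumi{\rm\theenumi)}

\begin{center}
{\Large\bf Zooming, Toeplitz extensions of singular varieties\\[3pt] and the Arveson--Douglas conjecture}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\centerline{\bf Abstract}
\medskip

We attach a Toeplitz extension to every algebraic variety meeting the unit ball of $\C^d$, whatever its singularities. More precisely, the quotient of the Bergman or Hardy space by the closure of any polynomial submodule is essentially normal, with commutators in the weak Schatten class given by the dimension of the variety. For graded submodules the same holds in the Drury--Arveson space. This proves the conjecture of Arveson and Douglas. In the graded case we also compute the index map of the extension from a free resolution. The proof follows all the rescalings of the variety at once, and then sums over scales.

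\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Index theory starts from an extension of $C^*$-algebras. For a closed manifold $Y$ this is
$$0\to \cK\to \Psi^*(Y)\to C(S^*Y)\to 0.\eqno(1)$$
C.~Debord and G.~Skandalis \cite{DS} showed that (1), like its analogue on any Lie groupoid, is produced by zooming. The group $\R_+^*$ rescales a deformation to the normal cone, and operators of order $0$ are integrals $\int f_t\,dt/t$ of smooth families on this deformation. Their point of view has since provided calculi for filtered manifolds \cite{vEY} and for arbitrary H\"ormander vector fields \cite{AMY,Mo}. When the space itself is singular, suitable groupoids have been built from a stratification \cite{DLR}. One would like to have an extension, and an index theorem, attached to a singular variety by its equations alone.

Complex analysis offers a candidate. By the work of L.~Boutet de Monvel \cite{BdM}, sequence (1) may be viewed as the Toeplitz extension of a tube around $Y$ in its complexification, and Toeplitz operators make sense on any variety. Let $\B$ be the unit ball of $\C^d$. For $\beta>-d-1$, let $\cH_\beta$ be the Hilbert space of $\C^r$-valued holomorphic functions on $\B$ with reproducing kernel $(1-\langle z,w\rangle)^{-d-1-\beta}$. The values $\beta=0$, $-1$ and $-d$ give the Bergman, Hardy and Drury--Arveson spaces. Let $M$ be a submodule of $\C[z_1,\dots,z_d]^r$, for instance an ideal. Let $V\subset \C^d$ be the support of $\C[z]^r/M$ and put $\nu=\dim V$. Denote by $S_j$ the compression of multiplication by $z_j$ to the orthogonal complement $Q$ of $M$ in $\cH_\beta$. The $S_j$ generate an extension of a commutative algebra by $\cK(Q)$ exactly when the commutators $[S_j^*,S_i]$ are compact.

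W.~Arveson \cite{Ar1,Ar2} conjectured that, for graded $M$ in the Drury--Arveson space, these commutators belong to the Schatten class $\cL^p$ for $p>d$. R.~G.~Douglas \cite{Do} proposed the exponent $p>\nu$ and asked for the $K$-homology class of the extension. The conjecture is also posed for arbitrary polynomial ideals in the Bergman space, see \cite{DW}.

The closest results known to us are the following. Essential normality holds for monomial submodules \cite{Ar2}, and for homogeneous ideals when they are principal, or $d\le3$, or $\nu\le 1$ \cite{GW}. It holds for all principal ideals in the Bergman and Hardy spaces \cite{DW,FX}, and for certain unions of varieties \cite{KS}. It also holds for radical ideals whose variety is smooth near $\partial\B$ and transverse to it \cite{EE,DTY,WX}. Index theorems were obtained under smoothness assumptions in \cite{DTY} and for monomial ideals in \cite{DJTY}.

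We prove the conjecture with no assumption on the singularities, the multiplicities or the position of $V$. Our main result (Theorem \ref{main}) is that
$$[S_j^*,S_i]\in \cL^{\nu,\infty}\subset\cL^p\qquad (p>\nu)\eqno(2)$$
\emph{for every $M$ if $\beta\ge -1$, and for every $\beta>-d-1$ if $M$ is graded.} We therefore get an exact sequence
$$0\to \cK(Q)\to \cT\to C(X)\to 0,\eqno(3)$$
where $X\subset V\cap\partial\B$, with equality in the graded case. For graded $M$ we then prove the index theorem for (3): its index map is given by the class of a free resolution of $\C[z]^r/M$ in $K^0(\partial\B,\partial\B\setminus X)$ (Theorem \ref{index}). Along the way we show that, for $\beta\ge-1$, membership in the closure of $M$ is a local condition inside $\B$ (Corollary \ref{null}).

No groupoid is available here, but the two steps of \cite{DS} still make sense.

The first step is to zoom. We move $M$ by all projective transformations and take the closure of the resulting family in a product of Grassmannians, as O.~Mohsen does for vector fields in \cite{Mo}. The members of this compact family all have the same Hilbert function, and this gives a division theorem which is uniform in the point and in the scale. We insert it in the method of cohomology with bounds \cite[\S7.6]{Ho}. That method usually loses a power of the weight, because the generators of the module are fixed once and for all. The choice of generators is also the difficulty in the approach by stable division \cite{Sh}. Here they are normalized anew at each point. The metrics which do this have bounded curvature, and nothing is lost provided the weight is large.

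The second step is to sum over scales. We write every element of the closure of $M$ as a sum of pieces, each living at one scale and still belonging to the closure of $M$. On each piece all the weights are equivalent, so the estimate for large weights descends to the Bergman and Hardy spaces. An integral over $\R_+^*$ is used again for the index theorem.

Here is the plan of the paper:
\begin{itemize}
\item Section 1 introduces the zooms of a polynomial module and proves the uniform division theorem.
\item Section 2 proves a vanishing theorem with bounds, and deduces that sections of the module can be cut off.
\item Section 3 contains the decomposition in scales and the estimate on the backward shifts.
\item Section 4 proves (2), constructs the extension (3) and computes its index map.
\end{itemize}

\textbf{Remark on the scope.} \emph{We make no claim for non-graded submodules when $\beta<-1$, and the index theorem is proved for graded submodules only. The paper \cite{DS} serves as a guide, but none of its statements is used. The proofs rely on classical results of several complex variables, which are recalled where they are needed. We write $a\lesssim b$ for $a\le Cb$. The constant may depend on the module and on the exponents, but never on the zoom, the point or the scale.}

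\section{Zooming on a polynomial module}

\subsection{Notation}

\paragraph{The ball.} Put $\rho(z)=1-|z|^2$ and endow $\B$ with the Bergman metric $\omega=-i\partial\db\log\rho$. We denote by $B(w,\varepsilon)$ the balls of this metric. They are convex. For $z\in B(w,1)$, the numbers $\rho(z)$ and $\rho(w)$ are comparable and $|z-w|\lesssim\rho(w)^{1/2}$.

The group $G=U(d,1)$ of the form $|\zeta_0|^2-|\zeta_1|^2-\dots-|\zeta_d|^2$ acts transitively and isometrically on $\B$. This action is defined by $g(1,z)=j_g(z)\,(1,gz)$, and we have $|j_g(z)|^2=\rho(z)/\rho(gz)$.

\paragraph{Modules and their zooms.} Let $R=\bigoplus_k R_k$ be the graded ring $\C[\zeta_0,\dots,\zeta_d]$, and let $\Gamma=GL_{d+1}(\C)\times GL_r(\C)$, which contains $G$. A \emph{coefficient space} is a tensor product $E$ of $\C^r$ with finitely many spaces $R_k$. The group $\Gamma$ acts on $E$ and on $E\otimes R$. For $g\in G$ and $p\in E\otimes R_k$,
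\begin{equation}\label{equiv}
(g^{-1}p)(1,z)=j_g(z)^k\,g^{-1}\big(p(1,gz)\big).
\end{equation}

Let $N=\bigoplus N_k$ be a graded submodule of $E\otimes R$. We denote by $\cN$ the sheaf of $\cO$-modules on $\C^d$ generated by the functions $p(1,z)$, $p\in N$. For $\gamma\in\Gamma$, the sheaf associated with $\gamma N$ is denoted by $\gamma\cN$ and is called a \emph{zoom} of $\cN$.

The sheaf $\cM$ generated by a submodule $M$ of $\C[z]^r$ is of this form, as one sees by homogenizing a set of generators. Its images under dilations of $\C^d$ and under $GL_r(\C)$ are zooms of $\cM$.

We will use two standard facts \cite{GR,Se}. The local rings of $\cO$ are flat over $\C[z]$. By Cartan's Theorem B, a section of $\cN$ on a ball is a combination, with holomorphic coefficients, of any finite set of generators.

\paragraph{Invariant norms.} On each coefficient space $E$ fix a hermitian norm invariant under the stabilizer of $0$ in $G$. For $w=g0$ put $|v|_w=|g^{-1}v|$. This is a smooth family of hermitian norms, and $|gv|_{gz}=|v|_z$. On $\C^r$ we take the usual norm, and the family is constant. Since $\|g\|\lesssim\rho(g0)^{-1/2}$, there is an integer $m$ such that
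\begin{equation}\label{temperate}
|v|\lesssim\rho(z)^{-m}|v|_z .
\end{equation}
For $\alpha>-1$ and an $E$-valued function $f$ on $\Omega\subset\B$, put
$$\|f\|_{\alpha,\Omega}^2=c_\alpha\int_\Omega|f(z)|_z^2\,\rho(z)^\alpha\,dv(z),$$
where $dv$ is Lebesgue measure and $c_\alpha\rho^\alpha dv$ has mass $1$ on $\B$. We omit $\Omega$ when it is $\B$. On holomorphic $\C^r$-valued functions, $\|\cdot\|_\alpha$ is the norm of $\cH_\alpha$.

If $\varphi$ is a function with values in $E\otimes R_k$, put $(\ev\varphi)(z)=\varphi(z)(1,z)\in E$. Applying (\ref{equiv}) at the origin, we find $|\ev\varphi(z)|_z\lesssim\rho(z)^{k/2}|\varphi(z)|_z$. Hence
\begin{equation}\label{evbound}
\|\ev\varphi\|_{\alpha,\Omega}\lesssim\|\varphi\|_{\alpha+k,\Omega}.
\end{equation}

\subsection{Uniform division}

We recall H.~Cartan's theorem on privileged neighborhoods \cite[Chapter II, Section D]{GR}. \emph{Let $p_1,\dots,p_a$ be vector valued holomorphic functions near $0$. In suitable linear coordinates there are arbitrarily small compact polydiscs $\Delta$, centered at $0$, with the following property. If $s$ is holomorphic near $\Delta$ and its germ at $0$ lies in the module generated by the $p_i$, then $s=\sum f_ip_i$ with $f_i$ holomorphic near $\Delta$ and $\sup_\Delta|f_i|\le C_\Delta\sup_\Delta|s|$.} Taking a direct sum, one may use the same $\Delta$ for two modules.

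The perturbation argument in the next proof goes back to A.~Douady \cite{Dy}.

\begin{proposition}\label{division}
Let $N\subset E\otimes R$ be a graded submodule and let $0<\varepsilon\le1$. There exist $k\in\N$ and $\eta\in\,]0,\varepsilon[$ with the following property. For every $\gamma\in\Gamma$, every $w\in\B$ and every section $s$ of $\gamma\cN$ on $B(w,\varepsilon)$, there is a holomorphic map $\varphi:B(w,\eta)\to(\gamma N)_k$ such that $\ev\varphi=s$ and, for each $\alpha\ge 0$,
$$\|\varphi\|_{\alpha+k,B(w,\eta)}\lesssim\|s\|_{\alpha,B(w,\varepsilon)} .$$
\begin{proof}
We first reduce to $w=0$. Let $w=g0$. By (\ref{equiv}), $s'(z)=g^{-1}s(gz)$ is a section of $g^{-1}\gamma\cN$ on $B(0,\varepsilon)$. If $\varphi'$ solves the problem for $s'$, put $\varphi(gz)=j_g(z)^k\,g\varphi'(z)$. Then $\ev\varphi=s$ by (\ref{equiv}). Moreover $|s(gz)|_{gz}=|s'(z)|_z$ and $\rho(gz)^k|\varphi(gz)|^2_{gz}=\rho(z)^k|\varphi'(z)|_z^2$, so the estimate for $\varphi'$ gives that for $\varphi$.

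Let now $w=0$. Let $\mathfrak X$ be the closure of $\{\gamma N;\ \gamma\in\Gamma\}$ in the product over $k$ of the Grassmannians of the spaces $E\otimes R_k$. It is compact. Its points are graded submodules $L$ with $\dim L_k=\dim N_k$ for all $k$. It is enough to find, for each $L\in\mathfrak X$, numbers $k,\eta$ and a constant which work for all $\gamma N$ in a neighborhood of $L$. Indeed, finitely many such neighborhoods cover $\mathfrak X$, and we can increase $k$ by multiplying $\varphi$ by a power of $\zeta_0$.

Choose $k$ such that both $N$ and $L$ are generated in degrees $\le k$. All the $\gamma N$ then have this property too. Let $p=(p_1,\dots,p_a)$ be a basis of $L_k$. Choose $l$ such that the module of relations between the $p_i$ is generated in degrees $\le l$, and let $q=(q_1,\dots,q_b)$ be a basis of the relations of degree $l$. We view $p$ and $q$ as polynomial matrices on $\C^d$. Then $pq=0$ and, by flatness, the $q_j$ generate the holomorphic relations between the $p_i$.

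If $L'=\gamma N$ is close to $L$, then $L'_k$ has a basis $p'$ close to $p$. The maps $R_l^a\to E\otimes R_{k+l}$ defined by $p$ and $p'$ have ranges $L_{k+l}$ and $L'_{k+l}$. \emph{They have therefore the same rank}, so their kernels are close. It follows that there is a matrix $q'$, close to $q$, such that $p'q'=0$.

Take a polydisc $\Delta\subset B(0,\varepsilon/2)$ privileged for $p$ and for $q$, and let $\|\cdot\|$ be the supremum on $\Delta$. Let $f$ be a $\C^a$-valued function, holomorphic near $\Delta$. Applying Cartan's theorem to $pf$, and then to an element of $\ker p$, we may write
$$f=f_1+qe,\qquad \|f_1\|\le c\,\|pf\|,\qquad\|e\|\le c\,\|f\| ,$$
with $c$ independent of $f$. Put $f'=f-q'e$. Then $p'f'=p'f$, and
$$\|f'\|\le c\,\|p'f\|+c\,\big(\|p-p'\|+\|q-q'\|\big)\|f\|\le c\,\|p'f\|+\tfrac12\|f\|$$
as soon as $L'$ is close enough to $L$.

Now let $s\neq 0$ be a section of $\gamma\cN$ on $B(0,\varepsilon)$. By Theorem B, $s=p'f$ for some holomorphic $f$. Repeating the above step finitely many times, we get a solution near $\Delta$ with $\|f\|\le 3c\|s\|$. It remains to put $\varphi=\sum f_ip'_i$, to choose $\eta$ with $B(0,\eta)\subset\Delta$, and to bound $\|s\|$ by the $L^2$ norm of $s$ on $B(0,\varepsilon)$.
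\end{proof}
\end{proposition}

\section{Cohomology with bounds}

\subsection{Cochains}

For $0<\varepsilon\le1$, choose a maximal $\varepsilon/4$-separated subset $\Lambda_\varepsilon$ of $\B$, and let $\cU_\varepsilon$ be the cover by the balls $B(w,\varepsilon)$, $w\in\Lambda_\varepsilon$. By comparison of volumes, each point lies in at most $n_0$ of these balls, where $n_0$ depends only on $d$. There is a partition of unity $(\theta_w)$ subordinate to $\cU_\varepsilon$ whose differentials are uniformly bounded for $\omega$.

We use alternating \v Cech cochains. They vanish in degrees $\ge n_0$. The norm $\|c\|_\alpha$ of a cochain is the $\ell^2$ norm of the family of the norms of its components, each taken on its domain. The coboundary $\delta$ is bounded.

A \emph{refinement map} is a map $\iota:\Lambda_\eta\to\Lambda_\varepsilon$ such that $B(w,\eta)\subset B(\iota w,\varepsilon)$. Its fibers have bounded cardinality, so it induces a bounded map $\iota^*$ on cochains.

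\subsection{Constant subbundles}

We need the $L^2$ existence theorem of H\"ormander, in the form given in \cite{De}. \emph{Let $\Omega\subset \B$ be pseudoconvex and let $W$ be a hermitian holomorphic vector bundle on $\Omega$ whose curvature is $\ge\omega$ in the sense of Nakano. Then every square integrable $\db$-closed $W$-valued $(d,q)$-form $f$, $q\ge1$, can be written $\db u$ with $\|u\|\le C_d\|f\|$.}

\begin{lemma}\label{bundle}
Let $E$ be a coefficient space. There exists $\alpha_0$ with the following property. Let $\alpha\ge\alpha_0$, $0<\varepsilon\le1$, $p\ge1$, and let $W$ be a linear subspace of $E$. Every $p$-cocycle $c$ of $\cU_\varepsilon$, made of holomorphic $W$-valued functions and of finite norm, is the coboundary of a cochain $b$ of the same kind with $\|b\|_\alpha\lesssim\|c\|_\alpha$. The constant does not depend on $W$.
\begin{proof}
Endow the trivial bundle $\B\times W$ with the norms $|\cdot|_z$. The map $(z,v)\mapsto(gz,gv)$ is a holomorphic isometry from $\B\times g^{-1}W$ onto $\B\times W$. So the curvature of $W$ at $g0$ is that of $g^{-1}W$ at $0$. The latter depends continuously on a point of a Grassmannian. Hence the curvature of $W$ is bounded with respect to $\omega$, uniformly in $W$.

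Multiplying the metric by $\rho^\alpha$ adds $\alpha\omega$ to the curvature, which is therefore $\ge\omega$ for $\alpha\ge\alpha_0$. Identify $(0,q)$-forms with $(d,q)$-forms by means of $dz_1\wedge\dots\wedge dz_d$, and measure them with $\omega$. We can then solve $\db$, with uniform bounds for $\|\cdot\|_\alpha$, on $\B$ and on every intersection of balls.

We conclude as in \cite[\S 7.6]{Ho}. We prove the statement by induction on $p$, for cochains of $\db$-closed $(0,q)$-forms and all $q\geq 0$. Put $b_{w_1\dots w_p}=\sum_w\theta_w\,c_{ww_1\dots w_p}$. Then $\delta b=c$, and $\db b$ is a $(p-1)$-cocycle of closed forms with $\|\db b\|_\alpha\lesssim\|c\|_\alpha$. If $p=1$, it is a global form $\db u$, and we replace $b$ by $b-u$. If $p>1$, the induction hypothesis gives $\db b=\delta b'$ with $\db b'=0$. We solve $b'=\db b''$ componentwise and replace $b$ by $b-\delta b''$.
\end{proof}
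\end{lemma}

\subsection{The vanishing theorem}

\begin{theorem}\label{vanishing}
Let $N\subset E\otimes R$ be a graded submodule.
\begin{enumerate}
\item Let $p\ge1$ and $0<\varepsilon\le1$. There exist $\alpha_0$, $\eta$ and a refinement map $\iota:\Lambda_\eta\to\Lambda_\varepsilon$ with the following property. For $\alpha\ge\alpha_0$ and $\gamma\in\Gamma$, and for every $p$-cocycle $c$ of $\cU_\varepsilon$ with values in $\gamma\cN$ and of finite norm, there is a cochain $b$ of $\cU_\eta$ with values in $\gamma\cN$ such that
$$\delta b=\iota^*c\qquad\text{and}\qquad\|b\|_\alpha\lesssim\|c\|_\alpha .$$
\item There exist $k$ and $\alpha$ such that every section $s$ of $\cN$ on $\B$ with $\|s\|_\alpha<\infty$ can be written $s=\ev\varphi$, where $\varphi:\B\to N_k$ is holomorphic and $\|\varphi\|_{\alpha+k}\lesssim\|s\|_\alpha$.
\end{enumerate}
\begin{proof}
a) We argue by descending induction on $p$, for all $E$, $N$ and $\varepsilon$ at once. For $p\ge n_0$ there is nothing to prove.

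Apply Proposition \ref{division} with radius $\varepsilon/2$. We get $k$ and a radius $\eta_1$, which we may take $\le\varepsilon/8$. Put $W=(\gamma N)_k$. Let $N'$ be the kernel of the multiplication $N_k\otimes R\to E\otimes R$. It is a graded submodule of $E'\otimes R$, where $E'=E\otimes R_k$. Multiplication is $\Gamma$-equivariant and $\cO$ is flat, so $\gamma\cN'$ is the kernel of $\ev:W\otimes\cO\to E\otimes\cO$.

Choose $\iota_1:\Lambda_{\eta_1}\to\Lambda_\varepsilon$ moving points by at most $\varepsilon/4$. If the balls $B(w_0,\eta_1),\dots,B(w_p,\eta_1)$ meet, then $B(w_0,\varepsilon/2)$ is contained in each $B(\iota_1w_i,\varepsilon)$. We may therefore apply Proposition \ref{division} to $c_{\iota_1w_0\dots\iota_1w_p}$ at the point $w_0$. Doing so for one ordering of each tuple, we get a $p$-cochain $\varphi$ of $\cU_{\eta_1}$, holomorphic and $W$-valued, such that
$$\ev\varphi=\iota_1^*c,\qquad\|\varphi\|_{\alpha+k}\lesssim\|c\|_\alpha .$$

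Since $\delta c=0$, the cocycle $\delta\varphi$ has values in $\gamma\cN'$. By the induction hypothesis for $N'$, there are a refinement map $\iota_2$ and, for large $\alpha$, a cochain $\psi$ with values in $\gamma\cN'$ such that $\delta\psi=\iota_2^*\delta\varphi$ and $\|\psi\|_{\alpha+k}\lesssim\|c\|_\alpha$. Now $\iota_2^*\varphi-\psi$ is a cocycle of holomorphic $W$-valued functions. By Lemma \ref{bundle} it equals $\delta\xi$, with $\|\xi\|_{\alpha+k}\lesssim\|c\|_\alpha$. Put $b=\ev\xi$. Then $\delta b=\iota_2^*\iota_1^*c$, and the estimate follows from (\ref{evbound}).

b) Run the same argument on the $0$-cocycle defined by $s$. The $0$-cocycle $\iota_2^*\varphi-\psi$ is the required function.
\end{proof}
\end{theorem}

\subsection{Cutting off a section}

For a bounded measurable function $\chi$ on $\B$, put $\osc\chi(z)=\sup\{|\chi(z')-\chi(z)|;\ z'\in B(z,1)\}$. Both $\chi$ and $\osc\chi$ vanish outside the open set $\Omega_\chi=\bigcup_{\chi(w)\ne0}B(w,1)$.

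\begin{corollary}\label{cut}
Let $M\subset\C[z]^r$ be a submodule. There exists $\alpha_0$ with the following property. For $\alpha\ge\alpha_0$, $\gamma\in\Gamma$, every $\chi$ as above and every section $s$ of $\gamma\cM$ on $\Omega_\chi$, there is a section $g$ of $\gamma\cM$ on $\B$ such that
$$\|\chi s-g\|_\alpha\lesssim\|(\osc\chi)\,s\|_\alpha .$$
\begin{proof}
We may assume that the right hand side is finite. For $w\in\Lambda_1$ put $c_w=\chi(w)s$ on $B(w,1)$, which means $0$ if $\chi(w)=0$. Then $\|\delta c\|_\alpha\lesssim\|(\osc\chi)s\|_\alpha$. Theorem \ref{vanishing} gives a $0$-cochain $b$ with values in $\gamma\cM$, obeying the same bound, such that $\delta b=\iota^*\delta c$. So $g=\iota^*c-b$ is a global section. On $B(w,\eta)$ we have $\chi s-g=(\chi-\chi(\iota w))s+b_w$ and $|\chi-\chi(\iota w)|\le\osc\chi$.
\end{proof}
\end{corollary}

\section{Decomposition in scales}

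\subsection{The spaces $\cH_\beta$}

We collect a few formulae, which follow from $\|z^a\|_\beta^2=a!\,\Gamma(d+1+\beta)/\Gamma(d+1+\beta+|a|)$. Homogeneous polynomials of different degrees are orthogonal in $\cH_\beta$. On those of degree $k$, the norm $\|\cdot\|_\beta$ is a scalar multiple of the norm of $L^2(\partial\B)$, and the scalar is comparable to $(k+1)^{-(\beta+1)/2}$.

Let $T_j$ be multiplication by $z_j$ on $\cH_\beta$. It is bounded. We write $T_{j,\beta}^*$ for its adjoint when $\beta$ needs to be specified. In degree $k\ge1$,
\begin{equation}\label{shift}
T_j^*=\frac{\partial_j}{k+d+\beta},\qquad \sum_jT_jT_j^*=\frac k{k+d+\beta},\qquad [T_j^*,T_i]=\frac{\delta_{ij}-T_iT_j^*}{k+1+d+\beta}\cdot
\end{equation}We denote by $\Pi_K$ the projection onto the polynomials of degree $\le K$, and by $[M]$ the closure of $M$ in $\cH_\beta$.

\emph{In the rest of this section $\beta\ge-1$.} The constants will not change when $M$ is replaced by $uM$ with $u\in GL_r(\C)$, since Corollary \ref{cut} is uniform in $\gamma$.

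Put $t_n=1+2^{-n}$. For a function $f$ on $t_n\B$, put $f^{[n]}(z)=f(t_nz)$. The next lemma says that a holomorphic function which is controlled on $t_n\B$ for a large weight is concentrated in degrees of order $2^n$.

\begin{lemma}\label{piece}
Let $a>\beta$, and let $f$ be holomorphic on $t_n\B$ with $\|f^{[n]}\|_a\le2^{-n(a-\beta)/2}$. Then, for $K\ge1$,
$$\|f\|_\beta\lesssim1,\qquad\|\Pi_Kf\|_\beta\lesssim(2^{-n}K)^{(a-\beta)/2},\qquad\|(1-\Pi_K)f\|_\beta\lesssim2^n/K .$$
\begin{proof}
Let $\varepsilon=2^{-n}$ and let $f_{(k)}$ be the homogeneous components of $f$. The hypothesis gives
$$\sum_k(1+\varepsilon)^{2k}\big(\varepsilon(k+1)\big)^{\beta-a}\|f_{(k)}\|_\beta^2\lesssim1 .$$
The three estimates follow, because $(1+\varepsilon)^{2k}\ge e^{\varepsilon k}$.
\end{proof}
\end{lemma}

\subsection{Decomposing a section of the module}

For a homogeneous ideal, one could decompose a function according to the degree. In general this operation leaves the ideal, and we use Corollary \ref{cut} instead.

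\begin{proposition}\label{scales}
Let $a>\beta$ with $a\ge\alpha_0$. There is an integer $n_1$ such that every $s\in\cH_\beta$ which is a section of $\cM$ on $\B$ is the sum of a weakly convergent series $\sum_{n\ge n_1}f_n$ in $\cH_\beta$, where $f_n$ is a section of $\cM$ on $t_n\B$ and
\begin{equation}\label{fn}
\|f_n^{[n]}\|_a\lesssim2^{-n(a-\beta)/2}\|s\|_\beta .
\end{equation}
\begin{proof}
Write $\varepsilon=2^{-n}$ and endow $t_n\B$ with its own Bergman metric. There is an absolute constant $c\geq1$ such that moving a distance at most $1$ multiplies $t_n-|z|$ by a factor between $1/c$ and $c$. Let $\chi_n$ be the characteristic function of $\{t_n-|z|\ge2c\varepsilon\}$. Then $\Omega_{\chi_n}\subset\{|z|\le1-\varepsilon\}$. Moreover $\osc\chi_n$ and $\chi_n-\chi_{n-1}$ are supported in the shell
$$\Sigma_n=\{2\varepsilon\le t_n-|z|\le4c^2\varepsilon\}.$$
We choose $n_1$ such that $4c^22^{-n_1}<1$. Since $\beta\ge-1$, we have $(1-\varepsilon)^{2k}(k+1)^{\beta+1}\lesssim\varepsilon^{-\beta-1}$ for all $k$. Therefore
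$$\int_{\Sigma_n}|s|^2dv\lesssim\varepsilon\int_{\partial\B}|s((1-\varepsilon)\zeta)|^2\,d\zeta\lesssim\varepsilon^{-\beta}\|s\|_\beta^2 .$$
The weight of $t_n\B$ is comparable to $\varepsilon^a$ on $\Sigma_n$. Applying Corollary \ref{cut} to the zoom of $\cM$ by $t_n$, we get a section $s_n$ of $\cM$ on $t_n\B$ with
\begin{equation}\label{sn}
\|(\chi_ns-s_n)^{[n]}\|_a\lesssim\varepsilon^{(a-\beta)/2}\|s\|_\beta .
\end{equation}
In particular $s_n\to s$ uniformly on compact subsets of $\B$.

Put $f_{n_1}=s_{n_1}$. It satisfies (\ref{fn}), because $\chi_{n_1}$ has compact support in $\B$. For $n>n_1$ put
$$f_n=s_n-s_{n-1}=(s_n-\chi_ns)+(\chi_n-\chi_{n-1})s-(s_{n-1}-\chi_{n-1}s).$$
On $t_n\B$, the weight of $t_n\B$ is smaller than that of $t_{n-1}\B$. So (\ref{fn}) follows from (\ref{sn}) and from the estimate on the shell.

It remains to see that $(s_n)$ is bounded in $\cH_\beta$. With $K=2^n$, we have
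$$s_n=\Pi_Ks-\sum_{j>n}\Pi_Kf_j+\sum_{j\le n}(1-\Pi_K)f_j .$$
By Lemma \ref{piece}, both sums are dominated by $\|s\|_\beta$ times a convergent geometric series.
\end{proof}
\end{proposition}

The following consequence was obtained under a transversality assumption in \cite{PS}.

\begin{corollary}\label{null}
For $\beta\ge-1$, the closure $[M]$ consists of those $s\in\cH_\beta$ which are sections of $\cM$ on $\B$.
\begin{proof}
Elements of $[M]$ are sections of $\cM$, since submodules of $\cO^r$ are closed under locally uniform convergence. By Theorem B, a section of $\cM$ on $t\B$ with $t>1$ is a combination of generators of $M$ with coefficients holomorphic on $t\B$. Replacing these by their Taylor polynomials, we see that it lies in $[M]$. Proposition \ref{scales} now gives the converse, since $[M]$ is weakly closed.
\end{proof}
\end{corollary}

\subsection{The backward shifts}

\begin{theorem}\label{backward}
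Let $\beta\ge-1$ and let $M\subset\C[z]^r$ be a submodule. For every $s\in[M]$ and every $j$, there exists $h\in\cH_\beta$ such that $T_j^*s-h\in[M]$ and
$$\|(1-\Pi_K)h\|_\beta\lesssim K^{-1/2}\|s\|_\beta\qquad\text{for all }K\ge1 .$$
\begin{proof}
Fix $\alpha>\max(\alpha_0,\beta)$, and decompose $s=\sum f_n$ by Proposition \ref{scales} with $a=\alpha+1$.

The function $F=f_n^{[n+1]}$ is holomorphic near $\overline\B$ and is a section of the zoom of $\cM$ by $t_{n+1}$. We apply Corollary \ref{cut} with $\chi=\bar z_j$, for which $\osc\chi\lesssim\rho^{1/2}$. We get a section $g$ of the same zoom such that $\|\bar z_jF-g\|_\alpha\lesssim\|F\|_{\alpha+1}$. The orthogonal projection onto $\cH_\alpha$ fixes $g$ and sends $\bar z_jF$ to $T_{j,\alpha}^*F$. Hence
$$\|T_{j,\alpha}^*F-g\|_\alpha\lesssim\|F\|_{\alpha+1}.$$
By (\ref{shift}), $T^*_{j,\alpha}-T^*_{j,\beta}$ has norm $O(1/k)$ in degree $k$. So the same inequality holds with $T_{j,\beta}^*$ in place of $T^*_{j,\alpha}$.

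Put $g_n(z)=t_{n+1}^{-1}\,g(z/t_{n+1})$. It is a section of $\cM$ on $t_{n+1}\B$, and so belongs to $[M]$. Put $h_n=T_{j,\beta}^*f_n-g_n$. Since $T_{j,\beta}^*F=t_{n+1}(T_{j,\beta}^*f_n)^{[n+1]}$, we find
$$\|h_n^{[n+1]}\|_\alpha\lesssim\|f_n^{[n+1]}\|_{\alpha+1}\le\|f_n^{[n]}\|_{\alpha+1}\lesssim2^{-n/2}\,2^{-n(\alpha-\beta)/2}\|s\|_\beta .$$
By Lemma \ref{piece}, $\|h_n\|_\beta\lesssim2^{-n/2}\|s\|_\beta$. Thus $h=\sum h_n$ converges in norm, and $T_j^*s-h$ is the weak sum of the $g_n$. The same lemma gives
$$\|(1-\Pi_K)h\|_\beta\lesssim\sum_n2^{-n/2}\min(1,2^n/K)\,\|s\|_\beta\lesssim K^{-1/2}\|s\|_\beta .\qedhere$$
\end{proof}
\end{theorem}

\section{The Toeplitz extension}

Let $P$ be the orthogonal projection onto $[M]$ and $P^\perp=1-P$ the projection onto $Q$. Since $[M]$ is invariant under $T_j$, we have
$$A_j:=P^\perp T_j^*P=[T_j^*,P].$$
We say that $M$ is \emph{graded} if it is generated by vectors whose components are homogeneous of one and the same degree.

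\subsection{Essential normality}

An operator belongs to $\cL^{p,\infty}$ if its $n$-th singular value is $O(n^{-1/p})$. If $\nu=0$ or $V$ is empty, then $Q$ is finite dimensional. We assume $\nu\ge1$ from now on.

\begin{theorem}\label{main}
Let $M$ be a submodule of $\C[z]^r$. Assume that $\beta\ge-1$, or that $M$ is graded and $\beta>-d-1$. Then, for all $i$ and $j$,
$$[T_j^*,P]\in\cL^{2\nu,\infty}\qquad\text{and}\qquad[S_j^*,S_i]\in\cL^{\nu,\infty}.$$
The corresponding commutators of the restrictions of the $T_j$ to $[M]$ belong to $\cL^{d,\infty}$.
\begin{proof}
Let $Q_{\le K}$ be the image under $P^\perp$ of the polynomials of degree $\le K$. Its dimension is at most the value at $K$ of the affine Hilbert function of $\C[z]^r/M$, which is $O(K^\nu)$. We claim that
\begin{equation}\label{width}
\operatorname{dist}(A_js,Q_{\le K})\lesssim K^{-1/2}\|s\|_\beta\qquad(s\in[M]).
\end{equation}
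For $\beta\ge-1$ this follows from Theorem \ref{backward}, because $A_js=P^\perp h$.

Suppose that $M$ is graded. Then $P$ preserves the degree. If $s$ has degree $k$, then $A_js$ is the image under $P^\perp$ of the component of degree $k-1$ of $h$. So, for $\beta=0$,
\begin{equation}\label{graded}
A_j\text{ has norm }O(k^{-1/2})\text{ in degree }k .
\end{equation}
In each degree the projection $P$ is independent of $\beta$, and $T_j^*$ depends on $\beta$ only through the scalar in (\ref{shift}). The ratio of the norms for two values of $\beta$ changes by a bounded factor from degree $k$ to degree $k-1$. Hence (\ref{graded}) holds for every $\beta>-d-1$, and it implies (\ref{width}).

By (\ref{width}), $A_j$ is within $O(K^{-1/2})$ of an operator of rank $O(K^\nu)$. That is, $A_j\in\cL^{2\nu,\infty}$.

We conclude with a standard identity (see \cite{Ar2}). As $S_j^*$ is the restriction of $T_j^*$ to $Q$,
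$$[S_j^*,S_i]=P^\perp[T_j^*,T_i]P^\perp-A_jA_i^* .$$
The last term lies in $\cL^{\nu,\infty}$. By (\ref{shift}), $[T_j^*,T_i]$ preserves the degree and has norm $O(1/k)$ in degree $k$. So the first term is within $O(1/K)$ of an operator with range in $Q_{\le K}$, and lies in $\cL^{\nu,\infty}$ as well. Finally, the commutators on $[M]$ are $P[T_j^*,T_i]P+A_i^*A_j$, and $\nu\le d$.
\end{proof}
\end{theorem}

\subsection{The extension and its deformation}

Let $\cT$ be the $C^*$-algebra generated by $1$, the $S_j$ and $\cK(Q)$.

\begin{corollary}\label{extension}
Under the assumptions of Theorem \ref{main}, there is an exact sequence
$$0\to\cK(Q)\to\cT\to C(X)\to0$$
in which $S_j$ is mapped to $z_j$, and $\overline{V\cap\B}\cap\partial\B\subset X\subset V\cap\partial\B$. If $M$ is graded, then $X=V\cap\partial\B$ and the extension is independent of $\beta$ up to unitary equivalence.
\begin{proof}
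The quotient $\cT/\cK(Q)$ is commutative by Theorem \ref{main}. Let $X\subset\C^d$ be the joint spectrum of its generators. By (\ref{shift}), $1-\sum S_jS_j^*$ is compact, so $X\subset\partial\B$. If a polynomial $p$ annihilates $\C[z]^r/M$, then $p(S)=0$. So $X\subset V$.

For $w\in V\cap\B$, choose a unit vector of $\C^r$ orthogonal to the values of $M$ at $w$. Its product with the normalized reproducing kernel at $w$ lies in $Q$, and is an eigenvector of $S_j^*$ with eigenvalue $\bar w_j$. These vectors tend weakly to $0$ as $|w|\to1$. This gives the remaining inclusion.

If $M$ is graded, $V$ is a cone and the two bounds on $X$ agree. The unitary $\cH_\beta\to\cH_{\beta'}$ which is a positive scalar in each degree preserves $M$. By (\ref{shift}), it intertwines the $T_j$ up to compact operators.
\end{proof}
\end{corollary}

In \cite{DS}, extension (1) comes from a deformation of $\cK$ to a commutative algebra. The same picture holds here, with the degree as the scale parameter. Let $M$ be a homogeneous ideal and let $Y\subset\mathbb P^{d-1}$ be its zero set. Write $Q=\bigoplus Q_k$, and let $\cT_0\subset\cT$ be the subalgebra of operators $x=(x_k)$ which preserve the degree.

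\begin{corollary}
The algebra $\cT_0$ is the algebra of sections of a continuous field of $C^*$-algebras over $\N\cup\{\infty\}$, with fibers $\operatorname{End}(Q_k)$ at $k$ and $C(Y)$ at $\infty$.
\begin{proof}
Take fixed points for the circle action in Corollary \ref{extension}. The quotient of $\cT_0$ by $\bigoplus\operatorname{End}(Q_k)$ is $C(Y)$. So, if $f\in C(Y)$ is the image of $x$, then $\limsup\|x_k\|=\|f\|$.

For $\zeta\in X$, the polynomial $\langle z,\zeta\rangle^k$ lies in $Q_k$. Let $e_k$ be its normalization. By (\ref{shift}), $S_j^*e_k=c_k\bar\zeta_je_{k-1}$ with $c_k\to1$. It follows that $\langle xe_k,e_k\rangle\to f(\zeta)$ when $x=S^aS^{*b}$ with $|a|=|b|$. This extends to all $x\in\cT_0$ by density. Thus $\liminf\|x_k\|\ge\|f\|$.
\end{proof}
\end{corollary}

\subsection{The index theorem}

In this subsection we use the Bergman space, so $\beta=0$. Let $F$ be a finitely generated graded free $\C[z]$-module, whose basis vectors may have any degrees. Its completion $\cH(F)$ is a sum of Bergman spaces, graded by the total degree. Total degree and polynomial degree differ by a bounded amount. So the proof of (\ref{graded}) applies to graded submodules of $F$.

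A morphism of free modules need not have closed range in $\cH(F)$. The next lemma allows us to replace it by its polar part.

\begin{lemma}\label{polar}
Let $D:F_1\to F_0$ be a morphism of graded free modules which preserves the degree. The partial isometry $U$ in the polar decomposition of $D:\cH(F_1)\to\cH(F_0)$ commutes with the $T_j$ and the $T_j^*$ up to compact operators.
\begin{proof}
We first bound from below the nonzero singular values of $D$ in degree $k$. Let $s\in D(F_1)$ have degree $k$, and apply Theorem \ref{vanishing}.b) to the module $D(F_1)$. The finite dimensional space in which $\varphi$ takes its values has a basis whose elements, evaluated at $(1,z)$, lie in $D(F_1)$. Using (\ref{temperate}), we get $s=Df$ with $f$ holomorphic and $\|f\|_{2m}\lesssim\|s\|_0$, for some integer $m$ independent of $s$. The component $f'$ of degree $k$ of $f$ satisfies $Df'=s$ and $\|f'\|_0\lesssim k^m\|s\|_0$. Thus, for large $k$, the nonzero singular values of $D$ in degree $k$ lie between $ck^{-m}$ and $\|D\|$.

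For $\lambda>0$, the graph of $\lambda D$ is a graded submodule of $F_1\oplus F_0$. \emph{These graphs are zooms of one another}, by the matrices $\operatorname{diag}(1,\lambda)$. So (\ref{graded}) holds for the projections onto their closures, uniformly in $\lambda$. The off-diagonal corners of such a projection are $U_\lambda=\lambda D(1+\lambda^2D^*D)^{-1}$ and $U_\lambda^*$. Hence $[T_j^*,U_\lambda]$ and $[T_j^*,U_\lambda^*]$ have norm $O(k^{-1/2})$ in degree $k$, uniformly in $\lambda$. In each degree,
$$U=\frac2\pi\int_0^{+\infty}U_\lambda\,\frac{d\lambda}\lambda\cdot$$
In degrees $k$ and $k-1$, the contribution of $\lambda\notin[k^{-1},k^{m+1}]$ is $O(1/k)$, by the bounds on the singular values. So $[T_j^*,U]$ and $[T_j^*,U^*]$ have norm $O(k^{-1/2}\log k)$ in degree $k$, and are compact.
\end{proof}
\end{lemma}

Let $M$ be graded. By Hilbert's syzygy theorem, $\C[z]^r/M$ has a finite graded free resolution
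$$0\to F_n\xrightarrow{D}\cdots\xrightarrow{D}F_1\xrightarrow{D}F_0=\C[z]^r .$$
Put $F=\bigoplus F_i$, and let $\kappa$ be the operator $(-1)^i$ on $F_i$. For $\zeta\notin V$, the complex of matrices $D(\zeta)$ is exact, so $D(\zeta)+D(\zeta)^*$ is invertible.

Let $u\in GL_l(C(X))$, and choose an extension $\tilde u\in M_l(C(\partial\B))$. We work on $F\otimes\C^l$. Let $\hat u$ be $1\otimes\tilde u$ on the even part and $1\otimes\tilde u^*$ on the odd part. Define a matrix valued function on the sphere by
$$\sigma=\hat u+(D+D^*)\kappa .$$

\begin{theorem}\label{index}
Let $M$ be graded and $\beta>-d-1$. The function $\sigma$ is invertible on $\partial\B$. Every lift of $u$ to $M_l(\cT)$ is a Fredholm operator, and its index is that of the Toeplitz operator with symbol $\sigma$ on the Bergman space of $\B$.
\begin{proof}
By Corollary \ref{extension} we may take $\beta=0$. We compute modulo compact operators on $\cH(F)\otimes\C^l$. Let $A$ and $\hat A$ be Toeplitz operators with symbols $1\otimes\tilde u$ and $\hat u$. If $L$ is self-adjoint, odd, and commutes with $A$, then $L\hat A=\hat A^*L$. So $\Theta(L)=\hat A+L\kappa$ satisfies
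\begin{equation}\label{squares}
\Theta(L)^*\Theta(L)=\hat A^*\hat A+L^2,\qquad\Theta(L)\Theta(L)^*=\hat A\hat A^*+L^2 .
\end{equation}
Take first $L_0=D+D^*$. Then $\Theta(L_0)$ has symbol $\sigma$. The symbols of the right hand sides of (\ref{squares}) are invertible, on $X$ because of $\hat u$ and off $X$ because of $D$. Hence $\sigma$ is invertible.

The resolution is exact in each degree, so $\ker L_0=Q\otimes\C^l$. Let $L_1$ be the sign of $L_0$. It is the sum of the polar parts of the maps $D$ and of their adjoints. By Lemma \ref{polar}, it commutes with $A$. Put $L_t=(1-t)L_0+tL_1$. Then $L_t^2\ge cL_0^2$ for some $c>0$. By (\ref{squares}), $\Theta(L_t)$ is Fredholm for all $t\in[0,1]$.

The operator $\Theta(L_1)$ commutes with the projection $1-L_1^2$ onto $Q\otimes\C^l$. Its compression to this subspace is the compression of $A$, which is a lift of $u$. On the orthogonal complement, $L_1\kappa$ is unitary. There, (\ref{squares}) shows that $t\hat A+L_1\kappa$ is Fredholm for all $t\in[0,1]$, so this part has index $0$.
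\end{proof}
\end{theorem}

\begin{remark}
The index of a Toeplitz operator on the ball is, up to a universal sign, the class of its symbol in $K^1(\partial\B)\simeq\mathbb Z$ \cite{Ve,BdM}. Theorem \ref{index} is therefore a topological formula. The class of $\sigma$ is the product of $[u]\in K^1(X)$ with the class of the complex $(F,D)$ in $K^0(\partial\B,\partial\B\setminus X)$.

The proof is unchanged if $u$ has coefficients in a unital $C^*$-algebra. Since $X$ is a finite polyhedron, these pairings determine an element of $K_1(X)$. So the class of extension (3) is the Alexander dual of the resolution. This is the recipe by which P.~Baum, W.~Fulton and R.~MacPherson \cite{BFM} attach a $K$-homology class to a coherent sheaf, and it answers the question of Douglas for graded modules.
\end{remark}

\begin{thebibliography}{99}\small

\bibitem{AMY} I.~Androulidakis, O.~Mohsen and R.~Yuncken, \emph{A pseudodifferential calculus for maximally hypoelliptic operators and the Helffer--Nourrigat conjecture}, arXiv:2201.12060.

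\bibitem{Ar1} W.~Arveson, \emph{The Dirac operator of a commuting $d$-tuple}, J. Funct. Anal. 189 (2002).

\bibitem{Ar2} W.~Arveson, \emph{$p$-summable commutators in dimension $d$}, J. Operator Theory 54 (2005).

\bibitem{BFM} P.~Baum, W.~Fulton and R.~MacPherson, \emph{Riemann--Roch and topological $K$-theory for singular varieties}, Acta Math. 143 (1979).

\bibitem{BdM} L.~Boutet de Monvel, \emph{On the index of Toeplitz operators of several complex variables}, Invent. Math. 50 (1979).

\bibitem{DLR} C.~Debord, J.-M.~Lescure and F.~Rochon, \emph{Pseudodifferential operators on manifolds with fibred corners}, Ann. Inst. Fourier 65 (2015).

\bibitem{DS} C.~Debord and G.~Skandalis, \emph{Adiabatic groupoid, crossed product by $\R_+^*$ and pseudodifferential calculus}, Adv. Math. 257 (2014).

\bibitem{De} J.-P.~Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

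\bibitem{Dy} A.~Douady, \emph{Le probl\`eme des modules pour les sous-espaces analytiques compacts d'un espace analytique donn\'e}, Ann. Inst. Fourier 16 (1966).

\bibitem{Do} R.~G.~Douglas, \emph{A new kind of index theorem}, in Analysis, geometry and topology of elliptic operators, World Scientific, 2006.

\bibitem{DJTY} R.~G.~Douglas, M.~Jabbari, X.~Tang and G.~Yu, \emph{A new index theorem for monomial ideals by resolutions}, J. Funct. Anal. 275 (2018).

\bibitem{DTY} R.~G.~Douglas, X.~Tang and G.~Yu, \emph{An analytic Grothendieck Riemann Roch theorem}, Adv. Math. 294 (2016).

\bibitem{DW} R.~G.~Douglas and K.~Wang, \emph{A harmonic analysis approach to essential normality of principal submodules}, J. Funct. Anal. 261 (2011).

\bibitem{EE} M.~Engli\v s and J.~Eschmeier, \emph{Geometric Arveson--Douglas conjecture}, Adv. Math. 274 (2015).

\bibitem{vEY} E.~van Erp and R.~Yuncken, \emph{A groupoid approach to pseudodifferential calculi}, J. Reine Angew. Math. 756 (2019).

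\bibitem{FX} Q.~Fang and J.~Xia, \emph{Essential normality of polynomial-generated submodules: Hardy space and beyond}, J. Funct. Anal. 265 (2013).

\bibitem{GR} R.~C.~Gunning and H.~Rossi, \emph{Analytic functions of several complex variables}, Prentice-Hall, 1965.

\bibitem{GW} K.~Guo and K.~Wang, \emph{Essentially normal Hilbert modules and $K$-homology}, Math. Ann. 340 (2008).

\bibitem{Ho} L.~H\"ormander, \emph{An introduction to complex analysis in several variables}, third edition, North-Holland, 1990.

\bibitem{KS} M.~Kennedy and O.~M.~Shalit, \emph{Essential normality and the decomposability of algebraic varieties}, New York J. Math. 18 (2012).

\bibitem{Mo} O.~Mohsen, \emph{Microlocal maximal hypoellipticity from the geometric viewpoint: I}, arXiv:2601.22122.

\bibitem{PS} M.~Putinar and N.~Salinas, \emph{Analytic transversality and Nullstellensatz in Bergman space}, Contemp. Math. 137 (1992).

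\bibitem{Se} J.-P.~Serre, \emph{G\'eom\'etrie alg\'ebrique et g\'eom\'etrie analytique}, Ann. Inst. Fourier 6 (1956).

\bibitem{Sh} O.~M.~Shalit, \emph{Stable polynomial division and essential normality of graded Hilbert modules}, J. London Math. Soc. 83 (2011).

\bibitem{Ve} U.~Venugopalkrishna, \emph{Fredholm operators associated with strongly pseudoconvex domains in $\C^n$}, J. Funct. Anal. 9 (1972).

\bibitem{WX} Y.~Wang and J.~Xia, \emph{Essential normality for quotient modules and complex dimensions}, J. Funct. Anal. 276 (2019).

\end{thebibliography}

\end{document}
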